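\documentclass[11pt,reqno,letterpaper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\bS}{\mathbf S}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\haf}{haf}
\DeclareMathOperator{\wt}{wt}
\algrenewcommand{\algorithmicrequire}{\textbf{Input:}}
\algrenewcommand{\algorithmicensure}{\textbf{Output:}}

\title{A deterministic $(1+\varepsilon)$ approximation for the permanent of a diffuse expander}
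\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $B$ be an $n\times n$ doubly stochastic matrix with spectral gap $\gamma$ and entries at most $(\gamma/(100\log(n/\varepsilon)))^6$. We give a deterministic algorithm that returns $Q$ with $\per B\le Q\le(1+\varepsilon)\per B$ in time polynomial in $n/\varepsilon$. We also show that a polylogarithmic bound on the entries is what separates this case from the general one. The same conclusion for entries bounded by a small constant would give a deterministic FPTAS for the permanent of every nonnegative matrix, and for entries at most $(\log n)^{-0.99}$ it would give a quasipolynomial-time scheme.
\end{abstract}

\maketitle

\section{Introduction}

For $A\in\R_{\ge0}^{n\times n}$, write
\[
 \per A=\sum_{\sigma\in S_n}\prod_{i=1}^n A_{i,\sigma(i)}.
\]
This is the weighted number of perfect matchings in the bipartite graph whose edge $ij$ has weight $A_{ij}$.

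Exact evaluation is $\#\mathrm P$-hard~\cite{Valiant}, while the randomized algorithm of Jerrum, Sinclair, and Vigoda~\cite{JSV} attains relative error $\varepsilon$ in polynomial time. It is not known whether a deterministic algorithm can do the same, that is, whether the permanent has an FPTAS.

For arbitrary matrices, deterministic algorithms lose a large factor. The bound $e^n$ of Linial, Samorodnitsky, and Wigderson~\cite{LSW} was lowered to $2^n$ in~\cite{GS}, to $2^{n/2}$ in~\cite{AR}, and slightly further in~\cite{Anari,NP}. Dong and Jain~\cite{DJ} then reached $(1+\varepsilon)^n$, and Kudria, Luo, and Majid~\cite{KLM} reached $\exp(o(n))$. Relative error $\varepsilon$ is available only for special classes. For well-connected graphs, the results known to us require degree linear in $n$~\cite{Barvinok,Yi}.

We obtain relative error $\varepsilon$ on expanders as soon as the degree is polylogarithmic. Scaling rows and columns changes the permanent by a known factor, so we work with doubly stochastic matrices. Let $J$ be the matrix with all entries $1/n$. We say that a doubly stochastic matrix $B$ has \emph{gap} $\gamma\in(0,1]$ if $\norm{B-J}_2\le1-\gamma$.

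\begin{theorem}\label{thm:main}
Let $n\ge2$ and $0<\varepsilon\le1$, and let $B$ be an $n\times n$ doubly stochastic matrix with gap $\gamma$ such that
\begin{equation}\label{eq:hyp}
 \max_{i,j}B_{ij}\le\left(\frac{\gamma}{100\log(n/\varepsilon)}\right)^{6}.
\end{equation}
There is a deterministic algorithm that, given $B$ and $\varepsilon$, returns $Q$ satisfying
\[
 \per B\le Q\le(1+\varepsilon)\per B.
\]
Its running time is polynomial in $n/\varepsilon$ and the encoding length of $B$, with an absolute exponent.
\end{theorem}

For example, fix $b>0$ and $\gamma>0$. The theorem counts perfect matchings to relative error $n^{-b}$ in polynomial time in every $d$-regular bipartite graph with second eigenvalue at most $(1-\gamma)d$ and $d\ge C_{b,\gamma}\log^6n$. The analogous statement holds for nonbipartite graphs; see Theorem~\ref{thm:haf}.

One might hope that a good enough gap makes the bound on the entries unnecessary. Our second result shows that removing it is the whole problem. For $d\ge1$, let $\cB_d$ be the class of rational doubly stochastic matrices with entries at most $1/d$ and $\norm{B-J}_2\le3/\sqrt d$.

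\begin{theorem}\label{thm:reduction}
\leavevmode
\begin{enumerate}[(a)]
\item Fix an integer $d\ge2$. Suppose that a deterministic polynomial-time algorithm approximates the permanent of every $N\times N$ matrix in $\cB_d$ within a factor $1+1/N$. Then the permanent of every nonnegative rational matrix has a deterministic FPTAS.
\item Fix $0<\alpha<1$, and suppose the same for every $N\times N$ matrix in $\cB_{(\log N)^\alpha}$. Then the permanent of every nonnegative rational $n\times n$ matrix can be deterministically approximated within a factor $1+\varepsilon$ in time $\exp(\log^{O_\alpha(1)}(2n/\varepsilon))$ times a polynomial in the encoding length.
\end{enumerate}
\end{theorem}

Thus, for constant gap, the point at which the general problem begins lies between entries of size $(\log n)^{-6}$ and entries of size $(\log n)^{-1+o(1)}$.

\begin{remark}
We do not obtain an FPTAS for general matrices, and that question remains open. Note also that \eqref{eq:hyp} involves $\varepsilon$. For a fixed matrix with largest entry $\rho$, Theorem~\ref{thm:main} reaches accuracy $\varepsilon=n\exp(-\gamma\rho^{-1/6}/100)$ but not arbitrarily small $\varepsilon$. We have not optimized the exponent $6$.
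\end{remark}

\subsection{Computational model}

All inputs are rational, and running times count bit operations. The algorithm does not need to know $\gamma$.

With a slightly larger constant, Theorem~\ref{thm:main} applies to any $A$ that has a doubly stochastic scaling $B=D_1AD_2$ satisfying \eqref{eq:hyp}. Convex minimization finds this scaling to $q$ bits in time polynomial in $q$ and the length of $A$~\cite{KK}, and the result can be adjusted to an exactly doubly stochastic rational matrix. Since $\per B\ge n!/n^n$, taking $q=O(n+\log(1/\varepsilon))$ changes the permanent, the largest entry, and the gap by negligible relative amounts.

\subsection{Related work}

Gamarnik and Katz~\cite{GK} approximated the permanent of a bounded-degree expander within a factor $(1+\varepsilon)^n$. Barvinok~\cite{Barvinok} attained relative error $\varepsilon$ in quasipolynomial time for matrices with entries in a fixed interval $[a,1]$. Yi~\cite{Yi} gave an FPTAS for such matrices, and for dense supports of minimum degree $(1/2+\Omega(1))n$. His proof uses that the scaled entries are $O(1/n)$, which is also the regime of McCullagh's asymptotic formula~\cite{McCullagh}. Some connectivity assumption is needed in Theorem~\ref{thm:main}: Dagum and Luby~\cite{DL} showed that approximate counting in $n^{1-\delta}$-regular bipartite graphs is as hard as in all bipartite graphs.

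Moving an unmatched vertex along alternating edges goes back to Broder~\cite{Broder} and to Jerrum and Sinclair~\cite{JS}, and the ratios that we call hole weights are central in~\cite{JSV}. The random walk obtained by holding the matching fixed was used by Goel, Kapralov, and Khanna~\cite{GKK} to find perfect matchings in regular bipartite graphs. Ebrahimnejad, Nagda, and Oveis Gharan~\cite{ENO} used such walks to count in regular strong expanders by a randomized algorithm. Granet and Joos~\cite{GJ} combined them with switchings to estimate edge probabilities in dense regular expanders. Our Theorem~\ref{thm:identity}(a) is a quantitative, weighted estimate in the same spirit. The new step is to keep the error of the switching as an exact identity and iterate it.

Logarithmic-order expansions usually take quasipolynomial time to evaluate when the degree is unbounded, as in the method of Patel and Regts~\cite{PR}. Yin and Zhang~\cite{YZ} recently removed this loss for several spin systems by compressing sums of products. Lemma~\ref{lem:evaluate} serves a similar purpose by a different method. Finally, the balancing step in Section~\ref{sec:reduction} is an algorithmic form of the choice of vertex activities in~\cite{DJ}.

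\subsection{Notation and conventions}

Logarithms are natural, $[n]=\{1,\dots,n\}$, and $\norm{\cdot}_2$ is the operator norm. We identify a matrix with its weighted bipartite graph, and write $B^M=\prod_{uv\in M}B_{uv}$ for a matching $M$. A doubly stochastic matrix has positive permanent, and its largest entry is at least $1/n$.

A \emph{list} is a sequence $S=((x_1,y_1),\dots,(x_r,y_r))$ of (row, column) pairs. We write $(S,(u,v))$ for $S$ with the pair $(u,v)$ appended. If the rows of $S$ are distinct and its columns are distinct, the \emph{hole weight} of $S$ is
\[
 m(S)=\frac{\per(B-S)}{\per B},
\]
where $B-S$ is obtained by deleting these rows and columns. Otherwise $m(S)=0$. The value $m(S)$ depends neither on the order of the pairs nor on which row is paired with which column.

\subsection{Proof overview}

Along the segment from $J$ to $B$, the derivative of $\log\per$ is a linear combination of the hole weights of single pairs. It therefore suffices to compute such combinations to inverse-polynomial accuracy.

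\medskip

\paragraph{\bf Moving a hole}
Take a matching with a hole at row $u$. Choose a column with probabilities given by row $u$ of $B$, and move the hole to the row matched to that column. If the matching is held fixed and completed to a permutation matrix $M$, the hole performs a random walk with transition matrix $BM^{\mathsf T}$. This matrix is doubly stochastic with gap $\gamma$ for \emph{every} $M$. Hence, after $t\approx\gamma^{-1}\log(n/\varepsilon)$ steps, the position of the hole is almost uniform whatever the matching is.

A trajectory that meets neither itself nor another hole can be reversed without changing its weight. It follows that the hole weights are nearly constant, and that their deviation is accounted for by trajectories with a collision.

\medskip

\paragraph{\bf Expansion in diagrams}
The contribution of a colliding trajectory is a hole weight of a longer list, so the identity can be applied again. This gives a signed sum of weighted homomorphism counts of small connected graphs. Each collision closes one cycle, which gains a factor $\max B_{ij}$ and can be chosen in $t^{O(1)}$ ways. We may therefore stop at $k=O(\log(n/\varepsilon)/\log t)$ cycles, leaving only polynomially many graphs.

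These graphs can have treewidth of order $k$, so dynamic programming would take time $n^{O(k)}$. We order the vertices so that both the processed and the unprocessed parts stay connected. The tables for both parts then have total mass at most $n$, and small entries can be dropped.

\medskip

\paragraph{\bf The reduction}
Consider a doubly stochastic weighting of a tree whose branching numbers alternate between $4d$ and $d$. The root sends almost all of its weight into the tree. Nevertheless, the total weight of matchings that use the root is smaller by a factor $1-\Theta(1/d)$ for every two levels. Attaching a deep tree of this kind to each vertex of an arbitrary graph makes it an expander, while only giving each original vertex a tiny weight for being unmatched.

\section{An identity for the hole weights}\label{sec:identity}

In this section and the next, $B$ is doubly stochastic with entries at most $\rho$ and gap $\gamma$. Fix integers $t\ge10$ and $1\le k\le t$, put
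\[
 R=kt,\qquad \xi=n(1-\gamma)^{t/2},
\]
and assume that
\begin{equation}\label{eq:standing}
 10\rho t^6\le1,\qquad \xi\le\rho.
\end{equation}

Fix a list $S=((x_1,y_1),\dots,(x_r,y_r))$ and a column $v$. A \emph{pattern} $\pi$ describes $t$ steps, starting from the list $(S,(u_0,v))$. Each step $s\in[t]$ is of one of two kinds.
\begin{itemize}
\item In a \emph{fresh} step, a new pair of variables $(u_s,v_s)$ is appended to the list.
\item In a \emph{collision}, the pattern names a position of the current list, and $(u_s,v_s)$ denotes the pair in that position.
\end{itemize}
Let $b(\pi)$ be the number of collisions, let $S_\pi$ be the final list, and let $\pi_0$ be the pattern with no collision. For rows $u,z$, define
\begin{equation}\label{eq:T}
 T_\pi(u,z)=\sum \one_{\{u_t=z\}}\;m(S_\pi)\prod_{s=1}^tB_{u_{s-1}v_s}\prod_{s\text{ fresh}}B_{u_sv_s},
\end{equation}
where $u_0=u$ and the sum is over all values in $[n]$ of the variables introduced in fresh steps. Finally, set
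\[
 \Gamma(u)=\sum_{\pi\ne\pi_0}\sum_{z\in[n]}\bigl(T_\pi(u,z)-T_\pi(z,u)\bigr).
\]

\begin{theorem}\label{thm:identity}
\leavevmode
\begin{enumerate}[(a)]
\item Every list $S$ of length at most $R$ satisfies $m(S)\le2$.
\item If $S$ has length $r<R$, then for every row $u$ and column $v$,
\begin{equation}\label{eq:identity}
 m(S,(u,v))=m(S)-\sum_{a=1}^r\one_{\{v=y_a\}}m(S)+\Gamma(u)-\sum_{u'\in[n]}B_{u'v}\Gamma(u')+\cE,
\end{equation}
where $|\cE|\le4\xi$.
\end{enumerate}
\end{theorem}

Throughout the proof we write $\mu(u)=m(S,(u,v))$. Expanding the permanent along column $v$ gives
\begin{equation}\label{eq:laplace}
 \sum_{u'}B_{u'v}\,\mu(u')=\Bigl(1-\sum_{a=1}^r\one_{\{v=y_a\}}\Bigr)m(S).
\end{equation}
Both sides vanish if $S$ repeats a row or a column, or if $v$ is a column of $S$.

\subsection{The walk in a fixed matching}

Suppose that $(S,(u,v))$ has no repeated row or column, and let $M$ be a bijection between the remaining rows and columns. Let $\widetilde M$ be the permutation matrix formed by $M$ and the pairs of $(S,(u,v))$. Start at $u_0=u$. In step $s$, choose $v_s$ with probability $B_{u_{s-1}v_s}$, and let $u_s$ be the row paired with $v_s$ in $\widetilde M$. Denote the law of this walk by $\PP_M$.

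The rows $u_s$ form a Markov chain with transition matrix $P=B\widetilde M^{\mathsf T}$. This matrix is doubly stochastic, has entries at most $\rho$, and satisfies $\norm{P-J}_2\le1-\gamma$. Since $P^s-J=(P-J)^s$ for $s\ge1$, we have, for all rows $x,x'$,
\begin{equation}\label{eq:mixing}
 (P^s)_{xx'}\le\rho\quad(s\ge1),\qquad
 \Bigl|(P^s)_{xx'}-\frac1n\Bigr|\le\frac\xi n\quad(s\ge t/2).
\end{equation}
Every trajectory has a unique pattern. Step $s$ is a collision if $v_s$ is a column of the current list, and otherwise it is fresh.

\begin{lemma}\label{lem:walk}
If $(S,(u,v))$ has no repeated row or column, then
\[
 T_\pi(u,z)=\frac1{\per B}\sum_M B^M\,\PP_M(\text{the pattern is $\pi$ and }u_t=z).
\]
Otherwise $T_\pi(u,z)=0$. In all cases, $T_{\pi_0}(u,z)=T_{\pi_0}(z,u)$.
\end{lemma}

\begin{proof}
If the initial list has a repetition, so does $S_\pi$, and \eqref{eq:T} vanishes. Assume that it does not. Fix values of the fresh pairs, and let $F$ be the set of these pairs. The values describe a trajectory for $M$ with pattern $\pi$ exactly when $S_\pi$ has no repetition and $F\subseteq M$. In that case the trajectory has probability $\prod_sB_{u_{s-1}v_s}$, and
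\[
 \sum_{M\supseteq F}B^M=B^F\,m(S_\pi)\per B.
\]
Summing over the values proves the formula.

For $\pi_0$, the summand in \eqref{eq:T} is the product of the entries of $B$ along the path $u_0,v_1,u_1,\dots,v_t,u_t$, multiplied by a hole weight. The rows of that hole weight are those of $S$ together with $u_0,\dots,u_t$, and its columns are those of $S$ together with $v,v_1,\dots,v_t$. Both factors are unchanged when the path is reversed.
\end{proof}

\subsection{A bound on the hole weights}

\begin{proof}[Proof of Theorem~\ref{thm:identity}(a)]
Put $\theta=\rho tR$. Let $r<R$, suppose that $(S,(u,v))$ has no repetition, and let $z\notin\{x_1,\dots,x_r,u\}$. Fix $M$. If the walk has a collision, then $u_s=x_a$ for some $s\ge1$ and $a$, or $u_s=u_{s'}$ for some $s'<s$. There are at most $tr+t^2\le2tR$ such events. They satisfy
\begin{align*}
 \PP_M(u_s=x_a,\ u_t=z)&=(P^s)_{ux_a}(P^{t-s})_{x_az},\\
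 \PP_M(u_s=u_{s'},\ u_t=z)&=\sum_x(P^{s'})_{ux}(P^{s-s'})_{xx}(P^{t-s})_{xz}
 \le\Bigl(\max_x(P^{s-s'})_{xx}\Bigr)(P^{t-s+s'})_{uz}.
\end{align*}
Each bound is a product of entries of two powers of $P$ whose exponents sum to $t$. The first exponent is positive. If the second is zero, the product vanishes by the choice of $z$. Otherwise both are positive and one is at least $t/2$, so the product is at most $2\rho/n$ by \eqref{eq:mixing}. Using \eqref{eq:mixing} again, and $\xi\le\theta$, we obtain
\[
 \frac{1-5\theta}n\le\PP_M(\text{no collision and }u_t=z)\le\frac{1+\theta}n.
\]
The same holds with $u$ and $z$ exchanged. By Lemma~\ref{lem:walk},
\[
 \frac{1-5\theta}n\,\mu(u)\le T_{\pi_0}(u,z)=T_{\pi_0}(z,u)\le\frac{1+\theta}n\,\mu(z).
\]
Thus $\mu(z)\ge(1-6\theta)\mu(u)$ for every row $z$ outside $S$. The rows of $S$ carry weight at most $\rho r\le\theta$ in column $v$, so \eqref{eq:laplace} gives
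\[
 m(S)\ge(1-7\theta)\,m(S,(u,v)).
\]
By \eqref{eq:standing}, $7\theta R\le7\rho t^5\le1/2$. Induction on the length now bounds the hole weight of every list of length at most $R$ by $(1-7\theta)^{-R}\le2$.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:identity}(b)]
Let $\bar\mu=\frac1n\sum_z\mu(z)$. Lemma~\ref{lem:walk} and \eqref{eq:mixing} show that, for all rows $u,z$,
\[
 \sum_{z'}\sum_\pi T_\pi(u,z')=\mu(u),\qquad
 \Bigl|\sum_\pi T_\pi(z,u)-\frac{\mu(z)}n\Bigr|\le\frac{\xi\,\mu(z)}n.
\]
Sum the second estimate over $z$, using $\mu(z)\le2$, and subtract from the first. The terms with $\pi=\pi_0$ cancel by symmetry, which leaves
\[
 |\mu(u)-\bar\mu-\Gamma(u)|\le2\xi\qquad\text{for every row }u.
\]
Average this inequality over $u'$ with weights $B_{u'v}$, and subtract the result from the inequality at $u$. The term $\bar\mu$ cancels, and \eqref{eq:laplace} gives \eqref{eq:identity}.
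\end{proof}

\section{An expansion in diagrams}\label{sec:expansion}

A \emph{diagram} is a connected bipartite multigraph $H$ with one marked edge, whose two vertex classes are called rows and columns. Fix a doubly stochastic matrix $W$ with entries at most $\rho$. For $\phi:V(H)\to[n]$, let $\wt(\phi)$ be the product of $B_{\phi(x)\phi(y)}$ over the edges $xy$, with $W$ in place of $B$ on the marked edge. Put
\[
 \hom(H)=\sum_\phi\wt(\phi),\qquad c(H)=|E(H)|-|V(H)|+1.
\]
Choose a spanning tree, bound each of the $c(H)$ remaining edges by $\rho$, and sum out the vertices one leaf at a time. This gives
\begin{equation}\label{eq:tree-bound}
 \hom(H)\le n\rho^{c(H)}.
\end{equation}

\begin{theorem}\label{thm:expansion}
There is a family of at most $t^{6k}$ diagrams $H_i$ with signs $\sigma_i\in\{\pm1\}$ such that
\[
 \Bigl|\sum_{u,v}W_{uv}\,m((u,v))-\sum_i\sigma_i\hom(H_i)\Bigr|\le4nt^{-k}+8nR\xi.
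\]
Each $H_i$ has at most $2kt$ edges. The family depends only on $t$ and $k$, and can be constructed in time $t^{O(k)}$.
\end{theorem}

The proof uses diagrams that carry holes. A \emph{listed diagram} $(H,\bS)$ is a diagram together with a sequence $\bS$ of (row, column) pairs of its vertices, in which no vertex is repeated. Its value is
\[
 \langle H,\bS\rangle=\sum_\phi\wt(\phi)\,m(\phi(\bS)).
\]
If $\bS$ is empty, the value is $\hom(H)$. We write $\bS^-$ for $\bS$ without its last pair.

\begin{lemma}\label{lem:step}
If $\bS$ has length $r$ with $1\le r\le R-t+1$, then
\begin{equation}\label{eq:step}
 \langle H,\bS\rangle=\langle H,\bS^-\rangle+\sum_{(H',\bS')}\pm\langle H',\bS'\rangle+\cE,\qquad|\cE|\le4\xi n\rho^{c(H)},
\end{equation}
where the sum is over an explicit family of listed diagrams. Each has $c(H')=c(H)+b$ for some $b\ge1$, at most $2t$ more edges than $H$, and a list of length at most $r+t-1$. At most $5(tR)^b$ terms have a given value of $b$.
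\end{lemma}

We first derive the theorem from this lemma.

\begin{proof}[Proof of Theorem~\ref{thm:expansion}]
Start with the diagram consisting of the marked edge, with its two endpoints as the list. Its value is $\sum_{u,v}W_{uv}m((u,v))$. Apply \eqref{eq:step} repeatedly to every term that has a nonempty list and $c(H)<k$.

Call a term \emph{primary} if it is the initial one or arises in the sum in \eqref{eq:step}. Passing to a new primary term increases $c$ by at least one and the length of the list by at most $t-1$. A term with $c(H)<k$ therefore has a list of length at most $1+(k-1)(t-1)\le R-t+1$, so the lemma applies. Every term that occurs has a list of length at most $R$.

A primary term with $c(H)<k$ undergoes at most $R$ applications of \eqref{eq:step} before its list is empty. It then leaves one term $\pm\hom(H)$, and these terms form our family. Along the way it produces at most $5R(tR)^b\le\Lambda^b$ primary terms with increment $b$, where $\Lambda=5tR^2\le5t^5$. If $N_c$ is the number of primary terms with $c(H)=c$, then
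\[
 N_0=1,\qquad N_c\le\sum_{b=1}^c\Lambda^bN_{c-b},
\]
and hence $N_c\le(2\Lambda)^c$. The family thus has at most $(2\Lambda)^k\le t^{6k}$ members, each with at most $1+2(k-1)t$ edges. To construct it, we generate only the terms with $c(H)<k$.

By \eqref{eq:standing}, $2\Lambda\rho\le1/t$. By Theorem~\ref{thm:identity}(a) and \eqref{eq:tree-bound}, the terms with $c(H)\ge k$ contribute at most
\[
 \sum_{c\ge k}(2\Lambda)^c\cdot2n\rho^c\le4nt^{-k}.
\]
The errors in \eqref{eq:step} add up to at most $\sum_{c\ge0}(2\Lambda)^c\cdot R\cdot4\xi n\rho^c\le8nR\xi$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Let $(u,v)$ be the last pair of $\bS$. For each $\phi$, apply \eqref{eq:identity} with $S=\phi(\bS^-)$ and the pair $(\phi(u),\phi(v))$. Multiply by $\wt(\phi)$ and sum over $\phi$. The term $m(S)$ gives $\langle H,\bS^-\rangle$, and \eqref{eq:tree-bound} bounds the error. We identify the remaining terms.

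\smallskip
\noindent\emph{The terms $\one_{\{v=y_a\}}m(S)$.}
Merge $v$ with the vertex $y_a$ and use the list $\bS^-$. Merging two distinct vertices of a connected graph increases $c$ by one. There are fewer than $R$ such terms.

\smallskip
\noindent\emph{The terms $\sum_zT_\pi(u,z)$.}
Put $b=b(\pi)\ge1$. Add the $2(t-b)$ fresh variables as new vertices and the $2t-b$ factors of $B$ in \eqref{eq:T} as new edges. Use the final list of the pattern, which has length $r+t-b$. The graph stays connected, and $c$ increases by $b$.

\smallskip
\noindent\emph{The terms $\sum_zT_\pi(z,u)$.}
Add a new row vertex $z$ and replace the last pair of $\bS$ by $(z,v)$. Perform the previous construction starting from $z$, and then merge its endpoint $u_t$ with $u$. These are distinct vertices, since $u_t$ is in the new list and $u$ is not. In particular, the list still has no repeated vertex. In total we have added $2t-b$ edges and $2(t-b)$ vertices.

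It remains to check that the graph is connected. If some collision uses a pair of $\bS^-$ or the pair $(z,v)$, then the first such collision joins the component of $z$ to a column of $H$. All later vertices are then attached to the resulting connected graph. If there is no such collision, all new vertices, including $u_t$, lie in the component of $z$, and the final merge joins it to $H$. Thus $c$ again increases by $b$.

\smallskip
\noindent\emph{The terms in $\sum_{u'}B_{u'v}\Gamma(u')$.}
Add a new row vertex $u'$ adjacent to $v$, which does not change $c$. Then use the previous two constructions with $u'$ in place of $u$.

\smallskip
A pattern with $b$ collisions is specified by the times of the collisions and by one of at most $r+t-1\le R$ list positions for each. Hence there are at most $(tR)^b$ such patterns. Each gives four terms, with at most $2t-b+1\le2t$ new edges. Together with the first group of terms, this proves the count.
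\end{proof}

\section{The algorithm}\label{sec:algorithm}

The procedure is given in Algorithm~\ref{alg:main}. It integrates the derivative of $\log\per B_s$, where
\[
 B_s=(1-s)J+sB,\qquad0\le s\le1.
\]
The subroutine \textsc{EvaluateDiagram}$(H,B_s,W,\delta)$ approximates $\hom(H)$, formed from the matrices $B_s$ and $W$, to additive error $\delta$.

\begin{algorithm}[htbp]
\caption{Deterministic approximation of the permanent of a diffuse expander}
\label{alg:main}
\begin{algorithmic}[1]
\Require A doubly stochastic matrix $B$ and $0<\varepsilon\le1$ satisfying \eqref{eq:hyp}.
\Ensure $Q$ with $\per B\le Q\le(1+\varepsilon)\per B$.
\State Set $\rho=\max_{i,j}B_{ij}$, and let $t$ be the largest integer with $10\rho t^6\le1$.
\State Let $k$ be the least integer with $t^k\ge(n/\varepsilon)^2$, and set $q=\lceil100n^2/\varepsilon\rceil$.
\State Construct the signed diagrams $(\sigma_i,H_i)$. \Comment{Theorem~\ref{thm:expansion}}
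\For{$j=0,\dots,q-1$ and $W\in\{B,J\}$}
\State $X_{j,W}\gets\sum_i\sigma_i\,\Call{EvaluateDiagram}{H_i,B_{j/q},W,\varepsilon t^{-6k}/100}$ \Comment{Lemma~\ref{lem:evaluate}}
\EndFor
\State $X\gets q^{-1}\sum_{j=0}^{q-1}(X_{j,B}-X_{j,J})$
\State \Return a rational number within a factor $e^{\pm\varepsilon/20}$ of $n!\,n^{-n}e^{X+\varepsilon/4}$.
\end{algorithmic}
\end{algorithm}

\subsection{\textsc{EvaluateDiagram}}

The running time in the next lemma does not depend on the treewidth of $H$.

\begin{lemma}\label{lem:evaluate}
Let $H$ be a connected multigraph. Suppose that each edge carries a nonnegative rational $n\times n$ matrix whose row and column sums are at most one. Then the total weight $\hom(H)$ of the maps $V(H)\to[n]$ can be deterministically computed to additive error $\delta$ in time polynomial in $n$, $|E(H)|$, $1/\delta$, and the encoding length of the matrices.
\end{lemma}

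\begin{proof}
We allow each vertex to carry a weight function $[n]\to[0,1]$. These are initially equal to one, and any loops are absorbed into them. The spanning tree argument for \eqref{eq:tree-bound} shows that a connected graph has total weight at most $1$ if the value of one vertex is fixed, and at most $n$ otherwise. Let $\tau$ be the reciprocal of a positive integer, to be chosen below.

\smallskip
\noindent\emph{A single block.}
Suppose first that $H$ is $2$-connected or has two vertices. Fix a vertex $o$ and a value $x\in[n]$. We approximate the total weight $G(x)$ of the maps that send $o$ to $x$.

There is an ordering $o=v_1,\dots,v_p$ in which every initial segment and every final segment induces a connected graph. An $st$-numbering has this property and can be found in linear time~\cite{LEC,ET}. Let $\partial_j$ be the set of vertices among $v_1,\dots,v_j$ that have a neighbor among $v_{j+1},\dots,v_p$. For $y\in[n]^{\partial_j}$, define two quantities.
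\begin{itemize}
\item $f_j(y)$ is the total weight of the assignments to $v_1,\dots,v_j$ that agree with $y$ and send $o$ to $x$. It includes the weights of these vertices and of the edges among them.
\item $g_j(y)$ is the total weight of the assignments to $v_{j+1},\dots,v_p$. It includes the weights of these vertices and of all edges meeting them, with the values on $\partial_j$ given by $y$.
\end{itemize}
Then $G(x)=\sum_yf_j(y)g_j(y)$ for every $j$. The initial segment is connected. So is the graph formed by the final segment, the set $\partial_j$, and the edges meeting the final segment. Therefore
\begin{equation}\label{eq:two-sided}
 \sum_yf_j(y)\le1,\qquad\sum_yg_j(y)\le n.
\end{equation}

The table $f_{j+1}$ is obtained from $f_j$ by a nonnegative linear map. We try the $n$ values of $v_{j+1}$, multiply by the new weights, and add up the entries that agree on $\partial_{j+1}$. We carry out this recursion, rounding every entry down to a multiple of $\tau$ at each stage and storing only the nonzero entries.

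The stored table is entrywise at most $f_j$, so it has at most $1/\tau$ entries by the first bound in \eqref{eq:two-sided}. The exact update preserves the inner product with $g_j$. Each rounding decreases this inner product by at most $\tau n$, by the second bound in \eqref{eq:two-sided}. Hence the final table, which is a single number $\widetilde G(x)$, satisfies $0\le G(x)-\widetilde G(x)\le p\tau n$.

\smallskip
\noindent\emph{The general case.}
Take a leaf block with $p$ vertices and cut vertex $o$. If only one block is left, let $o$ be any of its vertices. Compute $\widetilde G(x)$ for this block and each $x\in[n]$, omitting the weight of $o$. Delete the block except for $o$, and multiply the weight function of $o$ by $\widetilde G$, which takes values in $[0,1]$. The remaining graph has total weight at most $n$, so this operation loses at most $p\tau n^2$.

Repeat until one vertex remains, and sum its weight function. The sizes of the blocks add up to at most $2|V(H)|$, so it suffices to take $1/\tau=\lceil2|V(H)|n^2/\delta\rceil$. All numbers computed have polynomial length.
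\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $L=\log(n/\varepsilon)$. By \eqref{eq:hyp},
\[
 t\ge(10\rho)^{-1/6}-1\ge60L/\gamma.
\]
Hence $t\ge10$ and $k\le2L/\log t+1\le t$. Moreover,
\[
 \xi\le ne^{-\gamma t/2}\le n(\varepsilon/n)^{30}\le1/n\le\rho,
\]
so \eqref{eq:standing} holds. We also have $n\ge1/\rho\ge10t^6$. In particular $R\le n$, and the error in Theorem~\ref{thm:expansion} is at most $5\varepsilon/n\le\varepsilon/100$.

Every $B_s$ is doubly stochastic with entries at most $\rho$ and gap $\gamma$. Let $m_s$ denote its hole weights, and put $\ell(s)=\log\per B_s$. Then
\begin{align*}
 \ell'(s)&=\sum_{u,v}(B-J)_{uv}\,m_s((u,v)),\\
 \ell''(s)&=\sum_{u,v,u',v'}(B-J)_{uv}(B-J)_{u'v'}\,m_s((u,v),(u',v'))-\ell'(s)^2.
\end{align*}
Since $\sum_{u,v}|(B-J)_{uv}|\le2n$, Theorem~\ref{thm:identity}(a) gives $|\ell'|\le4n$ and $|\ell''|\le24n^2$. Thus the Riemann sum $q^{-1}\sum_{j<q}\ell'(j/q)$ differs from $\ell(1)-\ell(0)$ by at most $12n^2/q\le0.12\varepsilon$.

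By Theorem~\ref{thm:expansion} and Lemma~\ref{lem:evaluate}, each $X_{j,W}$ is within $\varepsilon/50$ of $\sum_{u,v}W_{uv}m_{j/q}((u,v))$. It follows that
\[
 |X-(\ell(1)-\ell(0))|\le0.16\varepsilon.
\]
As $\per J=n!/n^n$, the output satisfies
\[
 0\le\log\frac Q{\per B}\le0.46\varepsilon\le\log(1+\varepsilon).
\]

\smallskip
\noindent\emph{Running time.}
The choice of $k$ gives $t^{6k}\le t^6(n/\varepsilon)^{12}\le(n/\varepsilon)^{13}$. The algorithm therefore makes polynomially many calls to \textsc{EvaluateDiagram}, each with at most $2n$ edges and inverse-polynomial accuracy. Since $|X|\le4n+1$, the final exponential can also be approximated in polynomial time.
\end{proof}

\subsection{The hafnian}

For a symmetric matrix $B$ of even order $n$, let $\haf B$ be the total weight of the perfect matchings of $[n]$.

\begin{theorem}\label{thm:haf}
Theorem~\ref{thm:main} holds for the hafnian of a symmetric doubly stochastic matrix of even order, with $200$ in place of $100$ in \eqref{eq:hyp}.
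\end{theorem}

\begin{proof}
We describe the changes. Choose $t$ by the condition $20\rho t^6\le1$. Lists consist of pairs of vertices, and $m(S)=\haf(B-S)/\haf B$ if no vertex is repeated, with $m(S)=0$ otherwise.

In the walk, let $\widetilde M$ be the permutation matrix that exchanges the endpoints of each edge of $M$ and \emph{fixes} every vertex of $(S,(u,v))$. A collision now names a listed vertex as $v_s$. The vertex $u_s$ is its partner if it was added by a fresh step of the current walk, and $u_s=v_s$ otherwise. With these conventions, Lemma~\ref{lem:walk} and \eqref{eq:mixing} are unchanged. In \eqref{eq:laplace} and \eqref{eq:identity}, the sum of indicators runs over all $2r$ vertices of $S$.

In the proof of Theorem~\ref{thm:identity}(a), take $z$ outside $(S,(u,v))$. The collision events say that $u_s$ equals $v$, a vertex of $S$, $u_{s'}$, or $\widetilde M(u_{s'})$ for some $s'<s$. There are at most $4tR$ of them. For the last kind, the probability that it occurs and $u_t=z$ is at most
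\[
 \Bigl(\max_{x,x'}(P^{s-s'})_{xx'}\Bigr)\bigl(P^{s'}\widetilde MP^{t-s}\bigr)_{uz}.
\]
The matrix $P^{s'}\widetilde MP^{t-s}$ satisfies \eqref{eq:mixing} with exponent $s'+t-s$, and $\widetilde M_{uz}=0$. So this probability is again at most $2\rho/n$, and the proof goes through with $\theta=2\rho tR$.

Diagrams need no longer be bipartite and may have loops. Each step of the walk is joined by an edge to the previous position, and each fresh pair is joined by an edge. Hence the graphs in Lemma~\ref{lem:step} are still connected, and the increments of $c$ are the same. The number of choices per collision doubles. Thus $\Lambda$ doubles, the bound $2\Lambda\rho\le1/t$ persists, and there are at most $t^{7k}$ diagrams. We evaluate each to accuracy $\varepsilon t^{-7k}/100$.

Finally, $\haf J=(n-1)!!\,n^{-n/2}$, and the formula for $\ell'$ acquires a factor $1/2$. For $s<1$ we have $\haf B_s>0$, since all entries are positive. The bound on $\ell'$ then gives $\haf B>0$ by continuity.
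\end{proof}

\section{A reduction from arbitrary matrices}\label{sec:reduction}

For $W\in\R_{\ge0}^{n\times n}$, let $Z(W)=\sum_MW^M$, where the sum is over all matchings, including the empty one. We prove Theorem~\ref{thm:reduction} by combining two lemmas.

\begin{lemma}\label{lem:trees}
Let $d\ge2$ be an integer, let $K\ge1$ and $0<\eta\le1$, and let $W\in[0,K]^{n\times n}$ be rational. One can construct a matrix $B\in\cB_d$ of order $N$ and a rational $\Omega>0$ such that
\[
 \Bigl|\log\frac{\per B}{\Omega\,Z(W)}\Bigr|\le\eta,\qquad N\ge\frac1\eta,\qquad
 \log N=O\Bigl(d\log d\,\log\frac{dnK}\eta\Bigr).
\]
The running time is polynomial in $N$ and the encoding length of $W$.
\end{lemma}

\begin{lemma}\label{lem:balance}
Given a nonnegative rational $n\times n$ matrix $A$ and $0<\varepsilon\le1$, one can approximate $\per A$ within a factor $1+\varepsilon$ in deterministic polynomial time, using an oracle that approximates $\log Z(W)$ to additive error $\varepsilon/25$ for $W\in[0,4000n^2/\varepsilon^2]^{n\times n}$.
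\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Apply Lemma~\ref{lem:trees} with $K=4000n^2/\varepsilon^2$ and $\eta=\varepsilon/50$. Since $1/N\le\eta$, approximating $\per B$ within a factor $1+1/N$ implements the oracle in Lemma~\ref{lem:balance}. For fixed $d$, the order $N$ is polynomial in $n/\varepsilon$. This proves (a).

For (b), put $L=\log(2n/\varepsilon)$ and take $d=\lceil C_\alpha L^{1/(1-\alpha)}\rceil$. Then $\log N=O(d^{2-\alpha}\log^2d)$. As $\alpha(2-\alpha)<1$, we have $(\log N)^\alpha\le d$ if $C_\alpha$ is large enough. Hence $B\in\cB_{(\log N)^\alpha}$, and $N=\exp(L^{O_\alpha(1)})$.
\end{proof}

\subsection{Attaching trees}

\begin{proof}[Proof of Lemma~\ref{lem:trees}]
Let $h$ be the least even integer with $h\ge4d\log(100dn^2K/\eta)$. We first describe the construction for an arbitrary nonnegative $n\times n$ matrix $C$ with row and column sums at most $\beta\le1/d$. We call its $2n$ rows and columns the \emph{core}.

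\smallskip
\noindent\emph{The matrix.}
Make each core vertex $o$ the root of a tree of depth $h$. A vertex at depth $\ell-1$ has $\Delta_\ell$ children, where $\Delta_\ell=4d$ for odd $\ell$ and $\Delta_\ell=d$ for even $\ell$. Levels alternate between rows and columns, so the leaves have the same type as the root. Let $n_\ell=\Delta_1\cdots\Delta_\ell$, and note that $n_h=(2d)^h$.

Let $w_0^o$ be the row or column sum of $C$ at $o$. Give the edges between depths $\ell-1$ and $\ell$ the weight
\[
 w_\ell^o=\frac{1-w_{\ell-1}^o}{\Delta_\ell}\le\frac1d.
\]
Every vertex other than a leaf now has total weight one. A leaf $x$ of the tree at $o$ has slack $z_x=1-w_h^o\in[1/2,1]$. The graph has equally many rows and columns, so the row leaves and the column leaves have the same total slack $D$. Join each row leaf $x$ to each column leaf $y$ by an edge of weight $z_xz_y/D$.

The resulting matrix $B$ is doubly stochastic. Its entries are at most $1/d$, because $D\ge nn_h/2\ge d$. Its order satisfies $(2d)^h\le N\le2n(2d)^h$, which gives the stated bounds on $N$.

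The edges between leaves form a matrix of rank one, and $\norm C_2\le1/d$. The tree edges whose parent is a row form a matrix with row sums at most $1$ and column sums at most $1/d$. Its norm is therefore at most $d^{-1/2}$, and the same holds for the tree edges whose parent is a column. Thus the second singular value of $B$, which equals $\norm{B-J}_2$, is at most $1/d+2/\sqrt d\le3/\sqrt d$. Hence $B\in\cB_d$.

\smallskip
\noindent\emph{Its permanent.}
Consider a perfect matching of $B$. In the tree at $o$, let $e_\ell$ be the number of matching edges between depths $\ell-1$ and $\ell$, and let $e_{h+1}$ be the number of leaves not matched within the tree. Then $e_1\in\{0,1\}$ and $e_{\ell+1}=n_\ell-e_\ell$ for $1\le\ell\le h$. So $e_1$ determines all of these numbers.

Each nonroot internal vertex that is not matched to its parent chooses any one of its children, and so does the root if $e_1=1$. Summing over these choices, and including a factor $z_x$ for each remaining leaf, the tree contributes
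\[
 \prod_{\ell=1}^{h+1}(1-w_{\ell-1}^o)^{e_\ell}.
\]
Let $\omega_o$ be this product when $e_1=0$. Changing $e_1$ to $1$ changes $e_\ell$ by $(-1)^{\ell+1}$. This leaves one more leaf unmatched within the tree, and multiplies the product by
\[
 \tau_o=(1-w_0^o)\prod_{i=1}^{h/2}\frac{1-w_{2i}^o}{1-w_{2i-1}^o}.
\]
Since $w_{2i-1}^o\le1/(4d)$ and $w_{2i}^o\ge3/(4d)$, each factor in the product is at most $1-1/(2d)$. Therefore
\begin{equation}\label{eq:tau}
 \tau_o\le e^{-h/(4d)}\le\frac{\eta}{100dn^2K}.
\end{equation}

Let $F$ be the number of row leaves unmatched within their trees when no root is matched into its tree. Then $nn_h/2\le F\le nn_h$. The set $U$ of roots that are matched into their trees consists of $j$ rows and $j$ columns for some $j\le n$. The $F+j$ remaining leaves on each side can then be paired in $(F+j)!$ ways. With $\omega=F!\,D^{-F}\prod_o\omega_o$, we obtain
\begin{equation}\label{eq:gadget}
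 \per B=\omega\sum_U\per(C-U)\prod_{o\in U}\tau_o\prod_{a=1}^{|U|/2}\frac{F+a}D.
\end{equation}

\smallskip
\noindent\emph{The choice of $C$.}
Let $\tau$ and $D_0$ be the values of $\tau_o$ and $D$ when $C=0$, and put $\kappa=F/D_0\le2$. Choose
\[
 C=\kappa\tau^2W,\qquad\Omega=\omega\,(\kappa\tau^2)^n,
\]
where $\omega$ is computed for this $C$. By \eqref{eq:tau}, we may take $\beta=\eta/(50dn)$.

Passing from $C=0$ to this choice changes $w_\ell^o$ by at most $2^{-\ell}\beta$, and all of these weights are at most $1/2$. Hence
\[
 |\log(\tau_o/\tau)|\le4\beta,\qquad|\log(D/D_0)|\le2\beta.
\]
If $|U|=2j$, then $\per(C-U)=(\kappa\tau^2)^{n-j}\per(W-U)$. The corresponding summand in \eqref{eq:gadget} therefore equals $(\kappa\tau^2)^n\per(W-U)$ up to a factor whose logarithm has absolute value at most
\[
 10n\beta+n^2/F\le\eta.
\]
Here we used $F\ge2^h\ge2n^2/\eta$. Since $\sum_U\per(W-U)=Z(W)$, this proves the estimate. All exponents in the formula for $\Omega$ are at most $N$, so $\Omega$ can be computed in the stated time.
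\end{proof}

\subsection{Balancing}

For a vertex $v$, let $p_v=Z(W-v)/Z(W)$. This is the probability that $v$ is unmatched when $M$ is drawn with probability $W^M/Z(W)$. For a row $u$ and a column $v$, the Heilmann--Lieb inequality states that
\[
 Z(W)\,Z(W-u-v)\ge Z(W-u)\,Z(W-v);
\]
see~\cite{HL}, or~\cite[Section~2.2]{DJ} for a proof. The edge $uv$ belongs to $M$ with probability $W_{uv}Z(W-u-v)/Z(W)\le1$, so
\begin{equation}\label{eq:HL}
 W_{uv}\,p_u\,p_v\le1.
\end{equation}
Following~\cite{DJ}, we rescale the vertices to make the probabilities $p_v$ small and comparable.

\begin{proof}[Proof of Lemma~\ref{lem:balance}]
We can test whether $\per A=0$, so assume that $\per A>0$. After rescaling, we may also assume that the entries of $A$ are at most one. Put $\delta=\varepsilon/(20n)$, and start with $W=A$.

In each round, use the oracle to estimate every $p_v$ by a number $\widehat p_v$ within a factor $1.1$. Here $Z(W-v)$ is obtained by setting the row or column of $v$ to zero. Then proceed as follows.
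\begin{enumerate}[(i)]
\item If some $\widehat p_v<\delta/2$, halve the weights at one such vertex $v$.
\item Otherwise, if some $\widehat p_v>2\delta$, double the weights at one such vertex $v$.
\item Otherwise, stop.
\end{enumerate}
Weights increase only in case (ii), when every $p_u$ is at least $\delta/2.2$. By \eqref{eq:HL}, they never exceed $10/\delta^2=4000n^2/\varepsilon^2$, so all oracle calls are valid.

To bound the number of rounds, consider
\[
 \Phi=\log Z(W)-(1-\delta)\log\per W.
\]
We have $\Phi\ge0$, since $Z(W)\ge\max\{1,\per W\}$. Initially $\Phi\le n\log(n+1)+|\log\per A|$, which is polynomial in the input length.

Halving multiplies $Z(W)$ by $(1+p_v)/2$ and $\per W$ by $1/2$. As $p_v<0.55\delta$, it changes $\Phi$ by
\[
 \log(1+p_v)-\delta\log2\le-\delta/10.
\]
Doubling multiplies $Z(W)$ by $2-p_v$ and $\per W$ by $2$. As $p_v>1.8\delta$, it changes $\Phi$ by
\[
 \log(1-p_v/2)+\delta\log2\le-\delta/10.
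\]
The procedure therefore stops after polynomially many rounds.

At that point every $p_v$ is at most $2.2\delta$. A union bound over the rows shows that $M$ is perfect with probability at least $1-0.11\varepsilon$. Hence
\[
 (1-0.11\varepsilon)Z(W)\le\per W\le Z(W).
\]
The ratio $\per W/\per A$ is a known power of two, so one more oracle call determines $\per A$ within a factor $1+\varepsilon$.
\end{proof}

\end{document}
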